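\documentclass[a4paper]{article}
\usepackage{amssymb,mathtools,amsthm}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\newcommand*{\Z}{\mathbf{Z}}
\newcommand*{\R}{\mathbf{R}}
\newcommand*{\C}{\mathbf{C}}
\newcommand*{\EE}{\mathbf{E}}
\newcommand*{\fA}{\mathfrak{A}}
\newcommand*{\cA}{\mathcal{A}}
\newcommand*{\cH}{\mathcal{H}}
\newcommand*{\Mat}{\mathrm{Mat}}
\newcommand*{\ac}{\mathrm{ac}}
\newcommand*{\sco}{\mathrm{sc}}
\newcommand*{\sing}{\mathrm{s}}

\title{Ends of groups, free products and the absolutely continuous spectrum of Cayley graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

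\begin{document}
\maketitle

\begin{abstract}
The lamplighter group carries random walks with pure point spectrum and random
walks with singular continuous spectrum. We ask how the structure of a group
restricts these phenomena when nothing is assumed about the generating set.
We first show that every transitive graph with more than one end has absolutely
continuous spectrum, reaching up to the spectral radius. Our main result
describes the singular continuous spectrum of an arbitrary finite range
equivariant operator on an arbitrary free product: it is always induced from the
factors. As an application, no Cayley graph of a group that is virtually a free
product of abelian groups has singular continuous spectrum. The method also
settles the problem of absolute continuity for polynomials in free random
variables. If the variables have no atoms, every self-adjoint polynomial that
involves at least two of them has an absolutely continuous distribution, even
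when the variables themselves are singular.
\end{abstract}

\section{Introduction}

Physicists read the Lebesgue decomposition of a spectral measure as a statement
about transport, with the absolutely continuous part playing the role of a
conductor. The familiar homogeneous media, cubic lattices and the Bethe lattice,
conduct. Group theory has shown that a homogeneous medium can also be an
insulator.

Grigorchuk and \.Zuk \cite{GZ} found a Cayley graph of the lamplighter group
whose spectrum is pure point; see \cite{LNW} for many more examples of this kind.
Grigorchuk, Leemann and Nagnibeda \cite{GLN} identified this graph as the limit of
the de Bruijn and spider-web graphs, which explained the discrete spectrum
observed by Balram and Dhar \cite{BD}. They stress how much depends on the
generators: for the standard ones, the same group has no eigenvalues. With
suitable weights its spectrum is even singular continuous \cite{GV,MM}. The
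question of which spectral types occur on Cayley graphs is raised in
\cite[Section 7]{GS}.

Our aim is to find out what the group decides by itself, for all generating sets
at once. The classical case is that of virtually free groups. Their Green
functions are algebraic \cite{Ao,Wo}, and this excludes singular continuous
spectrum. For a free product $G_1*G_2$ with a generating set $S_1\cup S_2$,
$S_i\subset G_i$, the spectral measure is a free convolution, and the same
conclusion is a theorem of Belinschi \cite{Be}; see \cite{Ji} for multiplicative
convolution. Other generating sets lead to polynomials in free random variables.
Their distributions have no atoms when the variables have none \cite{SS,MSW}, and
have algebraic Cauchy transforms when the variables do \cite{SS,An2}. Under
further regularity assumptions they are not purely singular \cite{CS} and have
H\"older distribution functions \cite{BM}. To our knowledge, absolute continuity
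for a general polynomial has remained open, even for variables with bounded
densities.

Our first result is that an infinite transitive graph without absolutely
continuous spectrum must have exactly one end. More precisely, if there are
several ends, the spectral radius lies in the support of the absolutely continuous
part of the spectral measure (Theorem~\ref{ThmEnds}).

Our main result concerns a free product $G=G_1*\dots*G_m$ of arbitrary countable
groups and an arbitrary self-adjoint matrix $A$ over $\C G$. We prove that the
singular continuous subspace of $A$ splits into $A$-invariant pieces, one for each
coset of each factor, which are permuted by $G$ (Theorem~\ref{ThmStructure}). So a
wave with singular spectrum stays near finitely many cosets of the factors for all
time (Corollary~\ref{CorDynamics}).

For commutative factors we can say more: singular continuous spectrum of $A$
must be an algebraic image of the spectrum of a single factor
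(Theorem~\ref{ThmCommutative}). Hence no Cayley graph of a group that is virtually
a free product of abelian groups has singular continuous spectrum. For a free
product of torsion-free virtually abelian groups, every Cayley graph has purely
absolutely continuous spectrum (Corollary~\ref{CorAbelian}). Finally, we show that
every self-adjoint polynomial in free variables without atoms has an absolutely
continuous distribution, unless it is a polynomial in just one of them
(Theorem~\ref{ThmPolynomial}).

The starting point is that singular spectrum carries no current through a finite
cut. This principle belongs to the theory of trace class commutators
\cite{HH,Vo1}, and it was brought to free probability in \cite{CS}. In a free
product, it confines the generalized eigenvectors of energy $E$ by finitely many
algebraic relations. The new step is to differentiate these relations with respect
to $E$. We have no differentiable family at our disposal, so we use a derivation of
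the \emph{field} $\R$ that sends $E$ to $1$. One exists for all but countably many
$E$, and that is enough to control a measure without atoms.

Our methods need a finite cut. They say nothing about the lamplighter group
itself, and they do not decide whether a Cayley graph can have a Cantor set as its
spectrum.

Section~\ref{SecPrelim} fixes the notation. Section~\ref{SecCuts} treats currents
and graphs with several ends. The structure theorem is proved in
Section~\ref{SecFree}, and commutative factors are the subject of
Section~\ref{SecComm}. Section~\ref{SecExamples} returns to spider-web graphs and
lamplighters to show what cannot be improved.

\section{Definitions and preliminaries}\label{SecPrelim}

\subsection{Spectral measures}

Inner products are linear in the first variable, and $\xi\otimes\bar\eta$ is the
operator $\zeta\mapsto\langle\zeta,\eta\rangle\xi$.

Let $A$ be a bounded self-adjoint operator on a separable Hilbert space $K$. Let
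$\mu$ be a probability measure with the same null sets as the spectral resolution
of $A$. We write $\mu_\ac$, $\mu_\sco$ and $\mu_\sing$ for its absolutely
continuous, singular continuous and singular parts, and $K_\sco$, $K_\sing$ for the
corresponding subspaces. We use the decomposition
\[
K=\int^\oplus K_E\,d\mu(E),\qquad (A\xi)(E)=E\,\xi(E).
\]
An operator that commutes with $A$ acts fibrewise. A representation of a separable
$C^*$-algebra that commutes with $A$ is a direct integral of representations on the
spaces $K_E$ \cite[Chapter IV]{Ta}.

Graphs are connected and locally finite. If $A$ is the adjacency operator of a
vertex-transitive graph, we take for $\mu$ the spectral measure at a vertex. The
top of its support is the spectral radius $\rho=\|A\|$.

\subsection{Free products}

Let $(M_i,\tau_i)$, $1\le i\le m$, be von Neumann algebras with separable preduals
and faithful normal tracial states, and let $(M,\tau)$ be their free product. Fix
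separable, weakly dense, unital $C^*$-subalgebras $\fA_i\subset M_i$. They generate
an algebra $\cA$, with norm closure $\fA$. For groups, $\fA_i$ is the reduced
$C^*$-algebra of $G_i$ and $L^2(M)=\ell^2(G_1*\dots*G_m)$.

A \emph{reduced word} is a product of one or more elements of trace zero, each taken
from some $\fA_i$, with consecutive letters from different algebras. The reduced
words and $1$ span $\cA$. The trace-preserving conditional expectation
$\EE_i\colon\fA\to\fA_i$ kills all reduced words except the single letters from
$\fA_i$.

Let $P_i$ be the projection of $L^2(M)$ onto the closed span of $1$ and the reduced
words whose first letter is not from $\fA_i$. For groups this is a half of the
Bass--Serre tree, as in \cite{JV,Li}. Right multiplication by $\fA_j$ commutes with
$P_i$, except when $j=i$ and on the subspace $L^2(M_i)$, where
$P_i\xi=\tau(\xi)1$. Therefore
\begin{equation}\label{EqCut}
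(P_i\xi)x-P_i(\xi x)=\delta_{ij}\bigl(\tau(\xi)\,x-\tau(\xi x)\,1\bigr)
\qquad(x\in\fA_j,\ \xi\in L^2(M)).
\end{equation}
This is the liberation gradient of \cite{Vo2}. For the left action of $M_i$ we have
$L^2(M)=L^2(M_i)\otimes P_iL^2(M)$, and $P_i$ is the projection onto $1$ in the
first factor. So for $f=f^*\in\fA_i$, acting on the left,
\begin{equation}\label{EqSmall}
\|P_if\|=\|fP_i\|=\|f\|_2:=\tau(f^2)^{1/2}.
\end{equation}

\subsection{Linearization}\label{SubLin}

We need the self-adjoint linearization trick \cite{An1,BMS}. For every
$A=A^*\in\Mat_n(\cA)$ there are an integer $N$ and self-adjoint matrices
$a_i\in\Mat_N(\fA_i)$ such that
\[
L:=\sum_{i=1}^m a_i=\begin{pmatrix}0&\beta^*\\ \beta&Q\end{pmatrix},
\qquad A=-\beta^*Q^{-1}\beta,
\]
where $Q$ is invertible over $\cA$. Indeed, a product of letters is a corner entry
of the inverse of a unipotent bidiagonal matrix. Taking direct sums, we get
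$A/2=-\beta_2^*Q_0^{-1}\beta_1$ with $\beta_1,\beta_2$ scalar matrices and $Q_0$
unipotent. One then puts
$\beta=\bigl(\begin{smallmatrix}\beta_1\\ \beta_2\end{smallmatrix}\bigr)$ and
$Q=\bigl(\begin{smallmatrix}0&Q_0\\ Q_0^*&0\end{smallmatrix}\bigr)$.

The construction is formal. If $A$ is a polynomial in self-adjoint elements
$x_i\in\fA_i$, it gives $L=b_0+\sum_i b_ix_i$ with Hermitian scalar matrices $b_i$,
and the identities above hold in the free algebra.

Let $e$ be the projection of $\C^N$ onto the first $n$ coordinates, and put
\begin{equation}\label{EqLin}
r=\begin{pmatrix}I_n\\ -Q^{-1}\beta\end{pmatrix},\qquad\text{so that}\qquad
Lr=\begin{pmatrix}A\\0\end{pmatrix}=erA,\qquad r^*Lr=A.
\end{equation}

\section{Finite cuts and absolutely continuous spectrum}\label{SecCuts}

\subsection{Commutators of finite rank}

The following form of the principle mentioned in the introduction has a short
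proof.

\begin{lemma}\label{LemCurrent}
Let $P$ be a bounded operator with $AP-PA=\sum_{j=1}^l\xi_j\otimes\bar\eta_j$.
Then the operator
\[
T(E)=\sum_{j=1}^l\xi_j(E)\otimes\overline{\eta_j(E)}
\]
on $K_E$ is zero for $\mu_\sing$-almost every $E$.
\end{lemma}

\begin{proof}
Let $I$ be an interval centred at $E$, and let $1_I$ be its spectral projection.
Then $1_I[A,P]1_I=[(A-E)1_I,\,1_IP1_I]$ has norm at most $|I|\,\|P\|$. So for
$\zeta,\zeta'\in K$,
\[
\Bigl|\sum_j\langle 1_I\zeta,\eta_j\rangle\langle 1_I\xi_j,\zeta'\rangle\Bigr|
\le |I|\,\|P\|\,\|1_I\zeta\|\,\|1_I\zeta'\|.
\]
Divide by $\mu(I)^2$ and shrink $I$. By the differentiation theorem, for
$\mu$-almost every $E$ the left side tends to
$|\langle T(E)\zeta(E),\zeta'(E)\rangle|$, and
$\|1_I\zeta\|\,\|1_I\zeta'\|/\mu(I)$ has a finite limit. Moreover
$|I|/\mu(I)\to0$ for $\mu_\sing$-almost every $E$. Now let $\zeta,\zeta'$ run over
a countable set whose values are dense in almost every fibre.
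\end{proof}

\subsection{Graphs with more than one end}

We begin with a classical fact.

\begin{lemma}\label{LemShift}
A vertex-transitive graph with more than one end has a set of vertices $\Omega$
with finite edge boundary and an automorphism $g$ such that
$g\Omega\subsetneq\Omega$.
\end{lemma}

\begin{proof}
Take $\Omega$ with finite edge boundary such that $\Omega$ and $\Omega^c$ are
infinite. Let $F$ be a finite connected set containing the endpoints of the
boundary edges. Choose an automorphism $g_1$ with $g_1F\subset\Omega\setminus F$.
The connected set $F$ misses $g_1F$, so it misses one of the sets $g_1\Omega$,
$g_1\Omega^c$. Every vertex of that set is joined to $g_1F$ by a path avoiding $F$.
The set is therefore a proper subset of $\Omega$.

If it is $g_1\Omega$, we are done. Otherwise $g_1\Omega^c\subsetneq\Omega$. In the
same way we find $g_2$ with $g_2\Omega^c\subsetneq\Omega^c$, in which case we are
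done, or with $g_2\Omega\subsetneq\Omega^c$. In the last case
$g_1g_2\Omega\subsetneq\Omega$.
\end{proof}

\begin{theorem}\label{ThmEnds}
Let $\mu$ be the spectral measure of a vertex-transitive graph with more than one
end. Then $\mu_\ac\neq0$, and the spectral radius $\rho$ belongs to the support of
$\mu_\ac$. In particular, the spectrum has positive Lebesgue measure.
\end{theorem}

\begin{proof}
Take $\Omega$ and $g$ from Lemma~\ref{LemShift}. Let $P$ be multiplication by
$1_\Omega$, and let $U\delta_x=\delta_{gx}$. Then $U$ commutes with $A$, and
$[A,P]$ has finite rank. For a polynomial $f$ we compute the trace of $U[f(A),P]$ in
two ways. In the basis $(\delta_x)$ it equals
\[
\sum_x f(A)(g^{-1}x,x)\bigl(1_\Omega(x)-1_\Omega(g^{-1}x)\bigr)
=\sum_{x\in\Omega\setminus g\Omega}f(A)(g^{-1}x,x).
\]
By the Leibniz rule and cyclicity of the trace, it also equals
\[
\tr\bigl(Uf'(A)[A,P]\bigr)=\int f'(E)\,\tr\bigl(U_ET(E)\bigr)\,d\mu(E).
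\]
The function $\tr(U_ET(E))$ is integrable, and by Lemma~\ref{LemCurrent} only
$\mu_\ac$ contributes to the integral.

Take $f(E)=(E+\rho)^t$ with $t$ a large integer. All entries of $f(A)$ are
non-negative, and the $t$-th root of each of them tends to $2\rho$. If $\mu_\ac$
were carried by $[-\rho,\rho-\epsilon]$, the integral would be
$O\bigl(t(2\rho-\epsilon)^t\bigr)$. This is a contradiction.
\end{proof}

\section{The singular spectrum of free products}\label{SecFree}

Fix $A=A^*\in\Mat_n(\cA)$ and a linearization as in Subsection~\ref{SubLin}. Let
$K=L^2(M)^n$ be the space of row vectors. The matrix $A$ acts on $K$ by right
multiplication, as the adjacency operator of a right Cayley graph does. The algebra
$\fA$ acts on the left, and therefore on almost every $K_E$.

\subsection{Standing waves}

\begin{definition}
A \emph{standing wave} of energy $E\in\R$ consists of a representation of $\fA$ on a
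separable Hilbert space $\cH$ and a non-zero column $u\in\cH^N$ such that
$Lu=E\,eu$ and
\begin{equation}\label{EqWave}
\sum_{\alpha=1}^N(a_iu)_\alpha\otimes\bar u_\alpha
=\sum_{\alpha=1}^Nu_\alpha\otimes\overline{(a_iu)_\alpha}
\qquad(1\le i\le m).
\end{equation}
\end{definition}

Since $Q$ is invertible, $eu\neq0$. If $\Pi$ is a projection that commutes with
$\fA$ and $\Pi u\neq0$, then $\Pi u$ is again a standing wave.

\begin{proposition}\label{PropWave}
Let $u_1,\dots,u_N\in K$ be the rows of $r$. For $\mu_\sing$-almost every $E$, the
column $u(E)\in K_E^N$ is a standing wave of energy $E$, and the coordinates of
$eu(E)$ generate $K_E$ under $\fA$.
\end{proposition}

\begin{proof}
The vectors $u_1,\dots,u_n$ generate $K$, so their values generate almost every
fibre. The relation $Lr=erA$ gives $Lu(E)=E\,eu(E)$.

For a matrix $x$ over $\cA$ and a row $\xi$, put
$\Delta(x)\xi=(P_i\xi)x-P_i(\xi x)$. Then
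$\Delta(xx')\xi=(\Delta(x)\xi)x'+\Delta(x')(\xi x)$, and so
\[
\Delta(A)\xi=(\Delta(r^*)\xi)\,Lr+\bigl(\Delta(L)(\xi r^*)\bigr)r
+\Delta(r)(\xi r^*L).
\]
The top block of $r$ is constant and the bottom block of $Lr$ is zero. Hence the
first and the third term vanish. By \eqref{EqCut} the second one equals
\[
\tau(\xi r^*)\,a_ir-\tau(\xi r^*a_i)\,r
=\sum_\alpha\Bigl(\langle\xi,u_\alpha\rangle(a_iu)_\alpha
-\langle\xi,(a_iu)_\alpha\rangle u_\alpha\Bigr).
\]
Now \eqref{EqWave} follows from Lemma~\ref{LemCurrent}.
\end{proof}

Given a standing wave, write $u=Cy$. Here the coordinates of $y\in\cH^s$ form a
basis of the span of the $u_\alpha$, and $C$ is an injective $N\times s$ scalar
matrix. The next lemma says that the equation $Lu=Eeu$, once compressed by $C$,
splits into one equation for each factor.

\begin{lemma}\label{LemSplit}
There are Hermitian matrices $B_i\in\Mat_s(\C)$ such that
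\[
R_i:=C^*a_iC-B_i\quad\text{satisfies}\quad R_iy=0,
\qquad\text{and}\qquad \sum_iB_i=E\,C^*eC.
\]
\end{lemma}

\begin{proof}
Put $w=C^*a_iCy$. Then \eqref{EqWave} reads
$\sum_\gamma w_\gamma\otimes\bar y_\gamma=\sum_\gamma y_\gamma\otimes\bar w_\gamma$.
As the $y_\gamma$ are independent, each $w_\gamma$ lies in their span. So $w=B_iy$
for a scalar matrix $B_i$, and the same identity says that $B_i=B_i^*$. Finally,
$\sum_iB_iy=C^*Lu=E\,C^*eCy$.
\end{proof}

\subsection{Derivations of the field of real numbers}

A \emph{derivation} over a subfield $k\subset\R$ is an additive map
$D\colon\R\to\R$ that vanishes on $k$ and satisfies the Leibniz rule. We extend it
to $\C$ by $D(\sqrt{-1})=0$ and apply it to scalar matrices entry by entry. If $E$
is transcendental over $k$, there is a derivation over $k$ with $D(E)=1$.

If a Hermitian scalar matrix $R$ kills a vector $v$, then $(DR)v=-R\,Dv$, and
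therefore
\begin{equation}\label{EqHF}
v^*(DR)v=0.
\end{equation}
We need the same statement for matrices over $M_i$, where it is less obvious.

Fix self-adjoint elements $x_{i,1}=1,x_{i,2},\dots,x_{i,l}$ of $\fA_i$ such that
$a_i=\sum_ja_{i,j}\otimes x_{i,j}$ with Hermitian scalar matrices $a_{i,j}$. For
$b\in\Mat_s(\C)^l$, put
\[
X_i(b)=\sum_jb_j\otimes x_{i,j}.
\]
Let $\rk$ be the von Neumann rank of a matrix over $M_i$, normalized by $\rk I_s=s$.
It is lower semicontinuous in norm, and the rank of a block triangular matrix is at
least the sum of the ranks of the diagonal blocks. The next proof borrows from the
natural extensions of rank functions in \cite{Ja}.

\begin{lemma}\label{LemZariski}
For every $q\geq0$, the set $Y_{i,s,q}=\{b\in\Mat_s(\C)^l\mid\rk X_i(b)\le q\}$ is
Zariski closed.
\end{lemma}

\begin{proof}
Let $V$ be an irreducible component of the Zariski closure of $Y=Y_{i,s,q}$. Let
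$W_d$ be the space of polynomial functions of degree at most $d$ on $V$, and let
$h(d)=\dim W_d$. Multiplication by the linear function $X_i$ is given by a matrix
over $M_i$,
\[
X^{(d)}\colon W_d\otimes M_i^s\to W_{d+1}\otimes M_i^s .
\]
Since $Y\cap V$ is dense in $V$, evaluation at suitable $h(d+1)$ points of $Y\cap V$
is injective on $W_{d+1}$. Hence $\rk X^{(d)}\le q\,h(d+1)$.

Now take any $b\in V$, and filter $W_{d+1}$ by the order of vanishing at $b$. Choose
a basis adapted to this filtration that contains a basis of $W_d$. The square part
of $X^{(d)}$ indexed by the latter is block triangular, with all diagonal blocks
equal to $X_i(b)$. Hence $\rk X^{(d)}\geq h(d)\rk X_i(b)$. The function $h$ is
eventually polynomial, so $h(d+1)/h(d)\to1$. We get $\rk X_i(b)\le q$.
\end{proof}

Fix a countable field $k\subset\R$ with the following two properties. The entries of
all the $a_{i,j}$ lie in $k(\sqrt{-1})$, and the sets $Y_{i,s,q}$ with $q$ rational
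are defined over $k(\sqrt{-1})$.

\begin{lemma}\label{LemKernel}
Suppose that $R=X_i(b)$ is self-adjoint, and let $p$ be the projection onto its
kernel. Then $p\,X_i(Db)\,p=0$ for every derivation $D$ over $k$.
\end{lemma}

\begin{proof}
Let $V$ be the smallest algebraic set defined over $k(\sqrt{-1})$ that contains $b$.
It lies in $Y_{i,s,q}$ for all rational $q\geq\rk R$, so $\rk X_i\le\rk R$ on $V$.
The point $b$ is a smooth point of $V$, because the singular locus is a smaller set
defined over the same field. Applying $D$ to the equations of $V$, we see that $Db$
is tangent to $V$ at $b$.

Take a holomorphic curve $b(t)$ in $V$ with $b(0)=b$ and $b'(0)=Db$, and put
$R_t=X_i(b(t))$. For $t\neq0$ the matrix
\[
\begin{pmatrix}R&(R_t-R)/t\\0&R_t\end{pmatrix}
\]
is conjugate to $R\oplus R_t$, so its rank is at most $2\rk R$. The same bound holds
for its limit $\bigl(\begin{smallmatrix}R&X_i(Db)\\0&R\end{smallmatrix}\bigr)$.
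Gaussian elimination in the ring of affiliated operators, where $R$ is invertible
on $1-p$, shows that this limit has rank $2\rk R+\rk(p\,X_i(Db)\,p)$.
\end{proof}

\subsection{Singular vectors}

Let $\fA$ be represented on a separable Hilbert space $\cH$. There is a largest
$\fA_i$-invariant subspace on which the action of $\fA_i$ extends to a normal
representation of $M_i$. Let $\Sigma_i$ be the projection onto its orthogonal
complement. It lies in the centre of the von Neumann algebra generated by $\fA_i$ on
$\cH$.

Apply Kaplansky's density theorem on $\cH\oplus L^2(M_i)$. It gives a sequence
$f_t\in\fA_i$ with
\begin{equation}\label{EqApprox}
0\le f_t\le1,\qquad \|f_t\|_2\to0,\qquad f_t\to\Sigma_i\ \text{ strongly on }\cH.
\end{equation}
Any sequence with the first two properties tends to zero on the normal part. Thus
\begin{equation}\label{EqMeas}
\|\Sigma_i\xi\|^2=\lim_{\epsilon\to0}\ \sup\bigl\{\langle f\xi,\xi\rangle\ \big|\
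f\in\fA_i,\ 0\le f\le1,\ \|f\|_2<\epsilon\bigr\}.
\end{equation}

\begin{lemma}\label{LemOrth}
For all $x\in\fA$ we have
$\Sigma_i\,x\,\Sigma_j=\delta_{ij}\,\EE_i(x)\,\Sigma_i$.
\end{lemma}

\begin{proof}
Each $\Sigma_i$ commutes with $\fA_i$. It therefore suffices to prove that
$\Sigma_ix\Sigma_j=0$ in two cases. In the first, $x=1$ and $i\neq j$. In the
second, $x$ is a reduced word whose first letter is not from $\fA_i$ and whose last
letter is not from $\fA_j$.

In both cases $(1-P_i)x(1-P_j)=0$ on $L^2(M)$, with $x$ acting on the left. By
\eqref{EqSmall}, positive contractions $f\in\fA_i$ and $f'\in\fA_j$ satisfy
\[
\|fxf'\|\le\|x\|\,\bigl(\|f\|_2+\|f'\|_2\bigr).
\]
This inequality holds in $\fA$, and hence on $\cH$. We conclude by
\eqref{EqApprox}.
\end{proof}

Return to a standing wave. The matrix $R_i$ of Lemma~\ref{LemSplit} is $X_i(b)$ with
$b_j=C^*a_{i,j}C-\delta_{j1}B_i$. We write $DR_i$ for $X_i(Db)$. The following
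identity is an algebraic version of the Hellmann--Feynman formula.

\begin{proposition}\label{PropKey}
Let $u=Cy$ be a standing wave of energy $E$, let $\Pi$ be a projection commuting
with $\fA$, and let $D$ be a derivation over $k$. Then
\[
D(E)\,\|\Pi eu\|^2
=-\sum_{i=1}^m\bigl\langle(DR_i)\,\Sigma_i\Pi y,\ \Sigma_i\Pi y\bigr\rangle .
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{LemSplit} and the Leibniz rule,
\begin{equation}\label{EqDiff}
\sum_iDR_i=(DC)^*(L-Ee)C+C^*(L-Ee)\,DC-D(E)\,C^*eC.
\end{equation}
Put $y'=\Pi y$. Since $(L-Ee)Cy'=0$ and $L$ is self-adjoint, we obtain
\[
\sum_i\langle(DR_i)y',y'\rangle=-D(E)\,\|\Pi eu\|^2.
\]
The projection $\Sigma_i$ commutes with $R_i$ and $DR_i$. The vector
$(1-\Sigma_i)y'$ lies in a normal representation of $M_i$ and is killed by $R_i$. It
is thus fixed by the kernel projection of $R_i$. By Lemma~\ref{LemKernel}, it does
not contribute to $\langle(DR_i)y',y'\rangle$.
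\end{proof}

\subsection{The structure theorem}

We can now prove the main result.

\begin{theorem}\label{ThmStructure}
Let $A$ be a self-adjoint matrix over $\cA$. There are closed subspaces
$K_1,\dots,K_m$ of $K_\sco$ with the following properties.
\begin{enumerate}
\item Each $K_i$ is invariant under $A$ and under $M_i$.
\item Together they generate $K_\sco$ under $M$.
\item For $\xi\in K_j$, $\eta\in K_i$ and $x\in\fA$, we have
$\langle x\xi,\eta\rangle=\delta_{ij}\langle\EE_i(x)\xi,\eta\rangle$.
\end{enumerate}
In particular, if $G=G_1*\dots*G_m$ and $A$ is a self-adjoint matrix over $\C G$,
then
\[
K_\sco=\bigoplus_{i=1}^m\ \bigoplus_{gG_i\in G/G_i}gK_i ,
\]
and every summand is invariant under $A$.
\end{theorem}

\begin{proof}
The field $k$ is countable and $\mu_\sco$ has no atoms. So $\mu_\sco$-almost every
$E$ is transcendental over $k$ and satisfies Proposition~\ref{PropWave}. Fix such an
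$E$, and write $\Sigma_{i,E}$ for the projections $\Sigma_i$ on $K_E$.

Let $\Pi$ be the projection onto the orthogonal complement of the subrepresentation
generated by the ranges of the $\Sigma_{i,E}$. Then $\Sigma_{i,E}\Pi=0$ for all $i$.
Proposition~\ref{PropKey} with $D(E)=1$ gives $\Pi eu(E)=0$. Since $eu(E)$ generates
$K_E$, we have $\Pi=0$. Thus the ranges of the $\Sigma_{i,E}$ generate $K_E$.

By \eqref{EqMeas}, the projections $\Sigma_{i,E}$ depend measurably on $E$. Put
\[
K_i=\int^\oplus\Sigma_{i,E}K_E\,d\mu_\sco(E).
\]
Properties 1 and 2 are now clear, and property 3 is Lemma~\ref{LemOrth}. For groups
we have $\EE_i(g)=0$ whenever $g\notin G_i$, which gives the orthogonal
decomposition.
\end{proof}

In the language of \cite{Po}, the singular continuous part of $A$ intertwines into
the factors. For groups this has a dynamical meaning.

\begin{corollary}\label{CorDynamics}
Let $G=G_1*\dots*G_m$, and let $A$ be a self-adjoint matrix over $\C G$. For every
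$\xi\in K_\sing$ and $\epsilon>0$ there is a finite set $F\subset G$ such that, for
all $t\in\R$, the restriction of $e^{\sqrt{-1}\,tA}\xi$ to the complement of
$\bigcup_iFG_iF$ has norm less than $\epsilon$.
\end{corollary}

\begin{proof}
The vectors $\xi$ with this property form a closed $G$-invariant subspace, which
contains all eigenvectors. Let $\Sigma$ be the projection onto $K_i$. It suffices to
treat $\xi=\Sigma\delta$, where $\delta$ is a standard basis vector.

The commutant of $G_i$ carries the semifinite trace $\Tr$ obtained by summing
diagonal entries over $G_i\backslash G$. The projections $g\Sigma g^{-1}$,
$gG_i\in G/G_i$, are mutually orthogonal, so $\Tr\Sigma\le n$. Let $\chi$ be
multiplication by the indicator of the complement of $G_iF$. As $\Sigma$ commutes
with $A$,
\[
\bigl\|\chi\,e^{\sqrt{-1}\,tA}\Sigma\delta\bigr\|^2\le\Tr(\Sigma\chi\Sigma).
\]
The right side does not depend on $t$, and it tends to zero as $F$ exhausts $G$.
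\end{proof}

\section{Commutative factors}\label{SecComm}

\subsection{Free products of abelian groups}

In this subsection $M_i=L^\infty(\mu_i)$, where $\mu_i$ is any compactly supported
probability measure on $\R^{d_i}$, and $\fA_i$ is the algebra of continuous
functions on its support.

\begin{theorem}\label{ThmCommutative}
Let $A$ be a self-adjoint matrix whose entries are non-commutative polynomials in
the coordinate functions of the factors. There is a countable family of real
semialgebraic functions $\phi$, each defined on a subset of one of the spaces
$\R^{d_i}$, such that $\mu_\sco$ is absolutely continuous with respect to the sum of
the image measures $\phi_*\mu_i$.
\end{theorem}

\begin{proof}
We may take the $x_{i,j}$ to be monomials. Let $E$ be as in the proof of
Theorem~\ref{ThmStructure}, and write $u(E)=Cy$. Choose $i$ with $\Sigma_i\neq0$ on
$K_E$, and let $\mathsf P$ be the spectral measure of $\fA_i$ on $K_E$.

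For a Borel set $S\subset\R^{d_i}$, let $\Pi_S$ be the projection onto the
subrepresentation of $\fA$ generated by $\mathsf P(S)\Sigma_iK_E$. By
Lemma~\ref{LemOrth} and the commutativity of $\fA_i$, the map $S\mapsto\Pi_S$ is a
projection-valued measure, and
\[
\Sigma_j\Pi_S=\delta_{ij}\,\mathsf P(S)\Sigma_i .
\]
The measure $\nu(S)=\|\Pi_Seu(E)\|^2$ is non-zero, because $eu(E)$ generates $K_E$.
Let $\varrho$ be the matrix-valued measure with entries
$\varrho_{\gamma\gamma'}(S)=\langle\mathsf P(S)\Sigma_iy_\gamma,y_{\gamma'}\rangle$.
Proposition~\ref{PropKey} says that
\[
D(E)\,\nu(S)=-\int_S\tr\bigl((DR_i)(\theta)\,d\varrho(\theta)\bigr)
\]
for all $S$ and all derivations $D$ over $k$. Taking $D(E)=1$, we see that $\nu$ is
absolutely continuous with respect to $\tr\varrho$.

Pass to densities with respect to $\tr\varrho$. For almost every $\theta$ the matrix
$\varrho(\theta)$ is positive semidefinite, $R_i(\theta)\varrho(\theta)=0$, and
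\begin{equation}\label{EqDensity}
D(E)\,\nu(\theta)=-\tr\bigl((DR_i)(\theta)\,\varrho(\theta)\bigr).
\end{equation}
The exceptional set can be chosen independently of $D$, since both sides depend
linearly on the values of $D$ at finitely many numbers.

Suppose that $E$ is transcendental over $k(\theta)$. Choose a derivation over
$k(\theta)$ with $D(E)=1$. Then $(DR_i)(\theta)=D\bigl(R_i(\theta)\bigr)$, and the
right side of \eqref{EqDensity} vanishes by \eqref{EqHF}. So $\nu$ is carried by the
set
\[
\Theta_{i,E}=\{\theta\in\R^{d_i}\mid E\text{ is algebraic over }k(\theta)\}.
\]
We have shown that for $\mu_\sco$-almost every $E$ there is an $i$ such that the
spectral measure of $\fA_i$ in the vector $u(E)$ gives positive mass to
$\Theta_{i,E}$.

The set $\{(\theta,E)\mid\theta\in\Theta_{i,E}\}$ is a countable union of graphs of
semialgebraic functions $\phi$, namely the real roots of polynomials over $k$. Let
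$\omega_i$ be the joint spectral measure of $\fA_i$ and $A$ in the vector
$u\in K^N$. Its $\theta$-marginal is absolutely continuous with respect to $\mu_i$,
because $M_i$ acts normally on $K$. Let $Z\subset\R$ be a Borel set that is null for
all the measures $\phi_*\mu_i$. Then, for every $i$,
\[
\omega_i\{(\theta,E)\mid E\in Z,\ \theta\in\Theta_{i,E}\}=0 .
\]
By the previous paragraph, $\mu_\sco(Z)=0$.
\end{proof}

A semialgebraic function on the line or on a torus is real analytic on each of
finitely many connected open sets, which cover its domain up to a null set. On each
of them it is either constant or has non-zero gradient almost everywhere. So it maps
an absolutely continuous measure to a measure without singular continuous part. This
gives two corollaries.

\begin{corollary}\label{CorAbelian}
Let $G$ be a finitely generated group that has a free product of abelian groups as a
subgroup of finite index. Then no self-adjoint matrix over $\C G$ has singular
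continuous spectrum. If $G$ is an infinite free product of finitely many
torsion-free virtually abelian groups, then the spectral measure of every Cayley
graph of $G$ is absolutely continuous.
\end{corollary}

\begin{proof}
By the Kurosh theorem, in both cases $G$ has a subgroup of finite index of the form
$H=\Z^{n_1}*\dots*\Z^{n_m}$. A matrix over $\C G$ acts as a larger matrix over
$\C H$. Apply Theorem~\ref{ThmCommutative} to the Haar measures of the dual tori.

In the second case $G$ is torsion-free, and the kernel of the map onto the direct
product of the factors is free. Linnell \cite{Li} proved that if a torsion-free group
is an extension of a free group by an elementary amenable one, then every non-zero
element of its group ring is injective on $\ell^2$. So there are no eigenvalues.
\end{proof}

\begin{corollary}
Let $x_1,\dots,x_m$ be free bounded self-adjoint variables whose distributions have
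no singular continuous part. Then the same is true of every self-adjoint matrix of
polynomials in $x_1,\dots,x_m$.
\end{corollary}

\subsection{Polynomials in free variables}

For a single polynomial in variables without atoms, the hypothesis on the singular
continuous parts can be dropped.

\begin{theorem}\label{ThmPolynomial}
Let $x_1,\dots,x_m$ be free bounded self-adjoint variables whose distributions have
no atoms. Let $F$ be a self-adjoint non-commutative polynomial that is not a
polynomial in a single one of the variables. Then the distribution of
$F(x_1,\dots,x_m)$ is absolutely continuous.
\end{theorem}

We take $\fA_i=C^*(1,x_i)$. Note that $x_i$ has no eigenvector in $L^2(M)$. The
following lemma and its proof are essentially those of Mai, Speicher and Yin
\cite{MSY}.

\begin{lemma}\label{LemCount}
Let $\Lambda=c_0+\sum_ic_ix_i$ with $c_i\in\Mat_t(\C)$. Suppose that $\Lambda y=0$
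for a column $y\in L^2(M)^t$ with linearly independent coordinates. Then there is a
non-zero scalar row $v$ with $vc_i=0$ for all $i\geq0$.
\end{lemma}

\begin{proof}
Since $M$ is finite, there is a non-zero $y'\in L^2(M)^t$ with $\Lambda^*y'=0$. Fix
$i\geq1$, and let $P$ be the mirror image of $P_i$, defined by last letters. For
$z,z'\in M$ the columns $yz$ and $y'z'$ lie in the kernels of $\Lambda$ and
$\Lambda^*$. So the mirror image of \eqref{EqCut} gives
\[
0=\bigl\langle[\Lambda,P]\,yz,\ y'z'\bigr\rangle
=\sum_{\alpha,\gamma}(c_i)_{\alpha\gamma}\Bigl(\tau(y_\gamma z)\,
\overline{\tau(x_iy'_\alpha z')}
-\tau(x_iy_\gamma z)\,\overline{\tau(y'_\alpha z')}\Bigr).
\]
This means that the finite rank operator
$\sum_{\alpha,\gamma}(c_i)_{\alpha\gamma}\,y_\gamma\otimes\overline{y'_\alpha}$
commutes with $x_i$. It is therefore zero.

Choose $\zeta$ such that the row $v=(\langle\zeta,y'_\alpha\rangle)_\alpha$ is
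non-zero. The independence of the $y_\gamma$ gives $vc_i=0$ for all $i\geq1$. Then
$vc_0y=v\Lambda y=0$, and so $vc_0=0$ as well.
\end{proof}

The main step turns a standing wave into a statement about finite matrices. Let
$L=b_0+\sum_ib_ix_i$ be a linearization of $F$, with $a_1=b_0+b_1x_1$ and
$a_i=b_ix_i$ for $i\geq2$.

\begin{proposition}\label{PropMatrices}
Suppose that there is a standing wave whose energy $E$ is transcendental over $k$.
Then there are an index $i$ and a number $\lambda\in\R$ with the following property.
For every $d$ and every $X\in\Mat_d(\C)^m$, if $\lambda$ is an eigenvalue of $X_i$,
then $E$ is an eigenvalue of $F(X)$.
\end{proposition}

\begin{proof}
Write $u=Cy$ as before, and consider the self-adjoint operators of finite rank
\[
T_i=\sum_\alpha(b_iu)_\alpha\otimes\bar u_\alpha
=\sum_{\gamma,\gamma'}(C^*b_iC)_{\gamma\gamma'}\;y_{\gamma'}\otimes\bar y_\gamma
\qquad(i\geq1).
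\]
Condition \eqref{EqWave} says exactly that $T_i$ commutes with $x_i$.

\emph{Step 1: some $T_i$ is non-zero.} Otherwise $C^*b_iC=0$ for all $i\geq1$. Then
$C^*(b_0-Ee)Cy=0$, and so $C^*(b_0-Ee)C=0$. Apply to these identities a derivation
over $k$ with $D(E)=1$. As in \eqref{EqDiff}, we get
\[
C^*eC=(DC)^*(L-Ee)C+C^*(L-Ee)\,DC .
\]
Pairing with $y$ gives $\|eu\|^2=0$, which is false.

\emph{Step 2: reduction to one eigenvector.} Say $T_1\neq0$. There is a unit vector
$\xi$ with $x_1\xi=\lambda\xi$ and $T_1\xi=c\,\xi$, where $c\neq0$. Since the
distribution of $x_1$ has no atoms, $\Sigma_1\xi=\xi$. By Lemma~\ref{LemOrth},
$\langle x\xi,\xi\rangle$ is the value of the function $\EE_1(x)$ at $\lambda$, for
every $x\in\fA$.

Let $\cH_\lambda\subset L^2(M)$ be the closed span of $1$ and the reduced words whose
last letter is not from $\fA_1$. It follows that $w\mapsto w\xi$ identifies
$\cH_\lambda$ isometrically with the subrepresentation generated by $\xi$. In this
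model $\xi=1$, the variables $x_2,\dots,x_m$ act by left multiplication, and $x_1$
acts by
\begin{equation}\label{EqInduced}
\eta\mapsto x_1\eta-\tau(\eta)\,(x_1-\lambda).
\end{equation}
So $x_2,\dots,x_m$ have no eigenvectors in $\cH_\lambda$, and the only eigenvectors
of $x_1$ are the multiples of $\xi$.

Replace $u$ by its projection to $\cH_\lambda$. This compresses the $T_i$, so that
now $T_1=c\,\xi\otimes\bar\xi$ and $T_i=0$ for $i\geq2$. Write again $u=Cy$ with
$y\in\cH_\lambda^s$, choosing $y_1=\xi$. Then $C^*b_1C=c\,e_{11}$ and $C^*b_iC=0$ for
$i\geq2$, where $e_{11}$ is a matrix unit. The equation $C^*(L-Ee)Cy=0$ determines
the constant term, and we obtain an identity of formal linear polynomials:
\begin{equation}\label{EqRow}
C^*(L-Ee)C=c\,(x_1-\lambda)\,e_{11}.
\end{equation}

\emph{Step 3: counting relations.} Consider the rows of the $N\times s$ matrix
$\Lambda=(L-Ee)C$ as tuples of formal linear polynomials. We claim that they span a
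complex vector space of dimension at most $s$.

Each row is a relation between $y_1,\dots,y_s$ in $\cH_\lambda$. By
\eqref{EqInduced}, it extends by one scalar entry to a relation between
$y_1,\dots,y_s$ and $y_0:=x_1-\lambda$ in $L^2(M)$. These $s+1$ vectors are linearly
independent, since $y_0\notin\cH_\lambda$. So $s+1$ independent rows would contradict
Lemma~\ref{LemCount}.

\emph{Step 4: conclusion.} By \eqref{EqRow}, the span of the rows contains
$(x_1-\lambda,0,\dots,0)$. After scalar row operations, $\Lambda$ consists of this
row, at most $s-1$ other rows, and zero rows. If $\lambda$ is an eigenvalue of $X_1$,
then $\Lambda(X)$ has rank at most $(d-1)+(s-1)d<sd$. As $C$ is injective, the matrix
$L(X)-Ee$ is singular. Since $Q(X)$ is invertible, its Schur complement $F(X)-E$ is
singular too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmPolynomial}]
By \cite{SS}, a non-constant self-adjoint polynomial in free variables without atoms
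has a distribution without atoms. Suppose that $\mu_\sco\neq0$. By
Proposition~\ref{PropWave}, Proposition~\ref{PropMatrices} applies to uncountably
many $E$. The case $d=1$ shows that the pair $(i,\lambda)$ determines $E$. So for one
index, say $i=1$, infinitely many values of $\lambda$ occur.

Let $F_{\mathrm{top}}\neq0$ be the component of $F$ of highest total degree in
$x_2,\dots,x_m$. That degree is positive, because $F\notin\C[x_1]$. If one of our
values $\lambda$ is an eigenvalue of $X_1$, then
\[
\det\bigl(F(X_1,tX_2,\dots,tX_m)-E\bigr)=0\qquad\text{for all }t .
\]
The leading coefficient in $t$ gives $\det F_{\mathrm{top}}(X)=0$.

Now let $X$ be arbitrary. The polynomial
$t\mapsto\det F_{\mathrm{top}}(X_1+tI,X_2,\dots,X_m)$ has infinitely many zeros, so
it vanishes at $t=0$. Thus $F_{\mathrm{top}}$ takes only singular values, on matrices
of every size. This contradicts Amitsur's theorem \cite{Am}, by which every non-zero
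non-commutative polynomial takes an invertible value on matrices of some size.
\end{proof}

\begin{remark}
Freeness can be replaced by the hypothesis used in \cite{CS}. Suppose that
$x_1,\dots,x_m$ admit a dual system, that is, bounded operators $Y_i$ on $L^2(M)$
with $[Y_i,x_j]=\delta_{ij}\,1\otimes\bar1$. Conjugating by $\xi\mapsto\xi^*$, we may
assume this for the right action. Use $Y_i$ in place of $P_i$ in the proof of
Proposition~\ref{PropWave}. This gives $T_i=0$ for all $i$ and $\mu_\sing$-almost
every $E$. By Step 1 above, $\mu_\sing$ is carried by a countable set. There are no
atoms by \cite{CS,MSW}. So every non-constant self-adjoint polynomial in such
variables has an absolutely continuous distribution.
\end{remark}

\section{Examples and questions}\label{SecExamples}

\subsection{Spider-web graphs and lamplighters}

The absolutely continuous part provided by Theorem~\ref{ThmEnds} can be very small.
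The infinite spider-web graph $\mathcal S_{k,N,\infty}$ is transitive, $2k$-regular
and two-ended. The decomposition in \cite[Section 5]{GLN} turns its adjacency
operator into that of one weighted line and a family of finite paths. The line
carries the fraction $k^{-N}$ of the spectral measure, as found in \cite{BD} for
$k=2$. As $N\to\infty$ these graphs converge to the one-ended Diestel--Leader graph,
and the absolutely continuous part disappears.

The subspaces $K_i$ of Theorem~\ref{ThmStructure} can be non-zero. Let $A_0$ be a
weighted adjacency operator on the lamplighter group $\mathcal L_2$ with singular
continuous spectrum \cite{GV,MM}. Put
$G=(\mathcal L_2\times\langle z\rangle)*\langle t\rangle$, with $z$ of order two and
$t$ of infinite order, and let
\[
A=A_0+z+(1+z)(t+t^{-1})(1+z).
\]
The coefficients of $A$ are non-negative and its support generates $G$. The
projection $(1-z)/2$ commutes with $A$, and $A$ acts on its range as $A_0-1$.

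For many generating sets, on the other hand, singular spectrum of the factors is
destroyed.

\begin{corollary}
Let $m\geq2$. For $1\le i\le m$, let $S_i\not\ni1$ be a finite symmetric generating
set of a group $G_i$ whose Cayley graph has no eigenvalues. Let $S$ be a finite
symmetric generating set of $G_1*\dots*G_m$ that is a union of products
$S_{i_1}S_{i_2}\cdots S_{i_l}$ with consecutive indices distinct. Then the spectral
measure of the corresponding Cayley graph is absolutely continuous.
\end{corollary}

\begin{proof}
The adjacency operator is a polynomial in the adjacency operators of the factors,
which are free. It involves all of them, since $S$ generates. Apply
Theorem~\ref{ThmPolynomial}.
\end{proof}

\subsection{Two questions}

Theorem~\ref{ThmStructure} reduces the singular continuous part of $A$ to operators
that commute with the factors, but it does not show that these have finite range.
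Suppose that no self-adjoint matrix over $\C G_1$ or $\C G_2$ has singular continuous
spectrum. Is the same true for $G_1*G_2$? We have proved this for virtually abelian
factors only.

A finite cut gives a commutator of finite rank. A group with positive first
$\ell^2$-Betti number gives only Hilbert--Schmidt commutators, to which
Lemma~\ref{LemCurrent} does not apply. Must every Cayley graph of such a group have
absolutely continuous spectrum?

\end{document}
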